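\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[THM]{Definition}
\newtheorem{RMK}[THM]{Remark}
\newcommand{\e}{\epsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Id}{\mathrm{Id}}

\title[Minimal self-joinings of special flows]{Minimal self-joinings of special flows over all irrational rotations and typical interval exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Area-preserving surface flows with non-degenerate saddles are modelled by special flows under roofs with logarithmic singularities. We prove that a roof with one singularity gives a flow with the minimal self-joining property over every irrational rotation, whether the singularity is asymmetric, symmetric, or only a jump. We also prove this property over almost every interval exchange, hence for typical flows in every genus. All these flows are therefore prime and commute only with their own time maps.
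\end{abstract}
\maketitle

\section{\textbf{Introduction}}
Joinings, which go back to Furstenberg \cite{Fur}, describe the ways in which measure-preserving systems can be coupled. The couplings of a system with itself encode both its centralizer and its factors.

\begin{DEF}
A \textit{self-joining} of a flow $(X,(T_t),\mu)$ is a $(T_t\times T_t)$-invariant measure on $X\times X$ with both marginals equal to $\mu$. The image $\mu_\tau$ of $\mu$ under $\xi\mapsto(\xi,T_\tau\xi)$ is called \textit{off-diagonal}. An ergodic flow has the \textit{2-fold minimal self-joining property} if each of its ergodic self-joinings is $\mu\otimes\mu$ or off-diagonal.
\end{DEF}

The notion is due to Rudolph \cite{Rud}. Its classical examples, such as Chacon's map \cite{JRS} and the mixing rank one maps \cite{King}, come from cutting and stacking. We are interested in examples that come from flows on surfaces.

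\begin{DEF}
Let $R$ be an automorphism of the circle $\T=[0,1)$ with Lebesgue measure $\lambda$, and let $f$ be integrable with $\inf f>0$. Write $[x,s]$ for the class of $(x,s)\in\T\times\mathbb R$ under the relation $(x,s+f(x))\sim(Rx,s)$. The \textit{special flow} over $R$ under $f$ is $T_t[x,s]=[x,s+t]$. It preserves the normalized area $\mu$.
\end{DEF}

Von Neumann \cite{vN} studied roofs with jumps over rotations. Non-degenerate saddles of area-preserving flows produce logarithmic singularities, and the base is then an interval exchange transformation (IET). Asymmetric singularities, as in Arnol'd's flows \cite{Arn}, typically give mixing \cite{SK,Koc,U07,Rav}. Symmetric ones typically give weak mixing without mixing \cite{U09,U11}. For typical flows with asymmetric singularities, variants of Ratner's property \cite{Rat} show that non-product ergodic self-joinings have finite fibers \cite{FK,KKU}.

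Fr\k{a}czek and Lema\'nczyk \cite{FL09} obtained minimal self-joinings for certain piecewise absolutely continuous roofs over rotations of bounded type. Zhai \cite{Zhai} obtained them for one asymmetric logarithmic singularity over a full measure set of rotations, which contains neither the numbers of bounded type nor the Liouville numbers. That paper raises the same question for symmetric singularities, for von Neumann flows (see also \cite{FL06}), and in higher genus. We remove the arithmetic condition and treat these three cases. The precise assumptions on the roofs are in Section \ref{sec:special}.

\begin{THM}\label{thm:rot}
Let $\alpha$ be any irrational number and let
\[f(x)=-A_-\log x-A_+\log(1-x)+g(x),\qquad A_\pm\ge0,\quad \inf f>0,\]
with $g$ as in Definition \ref{def:roof}, for example $g\in C^2([0,1])$. The special flow over the rotation by $\alpha$ under $f$ has the minimal self-joining property if and only if $f$ does not extend continuously to the circle.
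\end{THM}

\begin{THM}\label{thm:iet}
For every irreducible permutation and almost every IET $R$ with this permutation, the following holds. Let $f$ have logarithmic singularities at the endpoints of the exchanged intervals, and be either asymmetric, or symmetric of saddle type. Then the special flow over $R$ under $f$ has the minimal self-joining property.
\end{THM}

\begin{COR}\label{cor:main}
Consider a typical area-preserving flow on a closed orientable surface, with at least one fixed point and only non-degenerate ones. Its restriction to each minimal component has the minimal self-joining property. These restrictions, like the flows with this property in Theorems \ref{thm:rot} and \ref{thm:iet}, are prime, mildly mixing, and have centralizer $\{T_t:t\in\mathbb R\}$.
\end{COR}

Here ``typical'' refers to the Katok fundamental class, see \cite{KKU}. If $f(x+\frac12)=f(x)$, the half-turn commutes with the flow over any rotation. So Theorem \ref{thm:rot} fails for two singularities, and Theorem \ref{thm:iet} fails for some minimal IETs.

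The proof does not go through Ratner's property or finiteness of fibers. Let $\nu$ be a non-product ergodic self-joining, and let $x,y$ be the base coordinates of a $\nu$-typical pair. As in \cite{FL09,Zhai}, we study the difference of Birkhoff sums $\Delta_m=f^{(m)}(x)-f^{(m)}(y)$ at times $m$ when $R^m$ is close to the identity. Bounded non-zero values of $\Delta_m$ are excluded by Ratner's principle that extra invariance forces the product measure. Our main new tool handles unbounded values: the Blum--Hanson averaging argument \cite{BH}, localized to an orbit segment, shows that the $\Delta_m$ cannot take many distinct values. We deduce that along a sequence of scales $y$ follows the orbit of $x$. Then $\nu$ is dominated by a limit of off-diagonal joinings, and we finish in the spirit of King's argument \cite{King}. For IETs we use scales at which $R$ is almost a rotation and Ulcigrai's cancellations \cite{U11} hold. Scales of a similar kind appear in \cite{FKU,BU}.

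\medskip\noindent\textbf{Relevant Questions:} We do not settle the case of power singularities (Kochergin flows), where $\Delta_m$ can be too large for Lemma \ref{lem:large}. It would also be interesting to know whether finite symmetries are the only obstruction for several logarithmic singularities over an arbitrary rotation.

\medskip\noindent\textbf{Outline of Paper:} Section \ref{sec:joining} collects facts on self-joinings. Section \ref{sec:special} fixes the class of flows and studies $\mu_\tau$ for large $\tau$. Section \ref{sec:shear} contains the constraints on $\Delta_m$ and a criterion for a joining to be off-diagonal. Theorem \ref{thm:rot} is proved in Section \ref{sec:rot}, and Theorem \ref{thm:iet} in Section \ref{sec:iet}.

\section{\textbf{Self-Joining}}\label{sec:joining}
In this section $(T_t)$ is a continuous ergodic flow on a separable metric space $X$ with an invariant Radon probability $\mu$. The flow has the \textit{minimal self-joining property} if, for every $k$, each ergodic $k$-fold self-joining is a product of images of $\mu$ under maps $\xi\mapsto(T_{t_1}\xi,\dots,T_{t_j}\xi)$. By the next result we only need $k=2$.

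\begin{PROP}[\cite{Ryz}, see also \cite{RT}]\label{prop:ryz}
A weakly mixing flow with the 2-fold minimal self-joining property has the minimal self-joining property.
\end{PROP}

\begin{LEM}\label{lem:omega}
Let the flow be weakly mixing, and let $\Omega$ be the set of generic points of an ergodic self-joining $\nu\ne\mu\otimes\mu$. Then $\Omega\cap(\Id\times T_p)\Omega=\emptyset$ for all $p\neq0$.
\end{LEM}
\begin{proof}
A common point would give $(\Id\times T_p)_*\nu=\nu$. Since $T_p$ is ergodic, the mean ergodic theorem in the second variable would then give $\nu=\mu\otimes\mu$.
\end{proof}

\begin{DEF}
A compact set $K\subset X\times X$ is \textit{thin} if, for some $p_0>0$, it is disjoint from $(\Id\times T_p)K$ whenever $0<|p|\le p_0$. The flow has the \textit{escape property} if for every thin $K$ and every $\beta>0$ there is an open $U\supset K$ with $\limsup_{|\tau|\to\infty}\mu_\tau(U)\le\beta$.
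\end{DEF}

Compact subsets of $\Omega$ are thin with every $p_0$. By compactness, for a thin $K$ and $\e>0$ there are an open $U\supset K$ and $\rho>0$ with
\begin{equation}\label{eq:thin}
\operatorname{dist}\big(U,(\Id\times T_p)U\big)>\rho\qquad\text{for }\e\le|p|\le p_0.
\end{equation}

\begin{LEM}\label{lem:escape}
Mixing implies the escape property, and the escape property implies weak mixing.
\end{LEM}
\begin{proof}
A thin set has infinitely many disjoint translates, so it is $\mu\otimes\mu$-null and has closed neighborhoods of arbitrarily small measure. Under mixing, $\mu_\tau\to\mu\otimes\mu$ weakly. This gives the first claim.

Suppose that $\psi\circ T_t=e^{i\omega t}\psi$ and $|\psi|=1$ on an invariant conull set, with $\omega\neq0$. Take a compact subset $Y$ of it with $\mu(Y)>3/4$ on which $\psi$ is continuous. Then $K=\{(\xi,\zeta)\in Y^2:\psi(\xi)=\psi(\zeta)\}$ is thin, and $\mu_\tau(K)\ge1/2$ for all $\tau\in\frac{2\pi}{\omega}\mathbb Z$.
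\end{proof}

\section{\textbf{Special flows with singularities}}\label{sec:special}
\noindent\textbf{Assumptions on the base.} Let $\Xi\subset\T$ be a finite set containing $0$, and put $d(x)=\operatorname{dist}(x,\Xi)$. The map $R$ is invertible, ergodic, and a translation on each component of $\T\setminus\Xi$. In Theorem \ref{thm:rot}, $\Xi=\{0\}$. In Theorem \ref{thm:iet}, $\Xi$ is the set of endpoints of the exchanged intervals.

\medskip\noindent\textbf{Assumptions on the roof function.}
\begin{DEF}\label{def:roof}
On each component $I=(\sigma,\sigma')$ of $\T\setminus\Xi$ we require
\[f(x)=-A^I_-\log(x-\sigma)-A^I_+\log(\sigma'-x)+g(x),\]
where $A^I_\pm\ge0$, $g\in C^2(\T\setminus\Xi)$ and $|g''|\le Cd^{-3/2}$. An end of $I$ is \textit{singular} if its coefficient is positive. Put $A=\sum_I(A_-^I-A_+^I)$. The roof is
\begin{itemize}
\item \textit{asymmetric} if $A\ne0$;
\item \textit{symmetric of saddle type} if $A=0$ and each end is singular or is the image under $R$ of a singular end;
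\item of \textit{von Neumann type} if no end is singular and $\int g'\ne0$.
\end{itemize}
\end{DEF}

Note that $|g'|\le Cd^{-1/2}$, $|f'|\le Cd^{-1}$ and $|f''|\le Cd^{-2}$. Rescaling time, we assume $f\ge1$, and we put $\bar f=\int f$.

We discard the countably many $R$-orbits that meet $\Xi$. The space $X$ of the remaining classes $[x,s]$ is metrizable in the quotient topology, and the flow is continuous on it. The \textit{coordinates} of a point are those with $0\le s<f(x)$. Let $\mathcal C$ be the space of continuous functions with compact support in $\{(x,s):x\notin\Xi,\ 0<s<f(x)\}$. It is dense in $L^2(\mu)$.

Birkhoff sums are defined for all $n\in\mathbb Z$ by $f^{(0)}=0$ and $f^{(n+1)}=f^{(n)}+f\circ R^n$. Set
\[S(x;n,h)=f^{(n)}(x+h)-f^{(n)}(x),\qquad B_n(x)=\big|(d^{-2})^{(n)}(x)\big|.\]

Asymptotic statements refer to a sequence whose index is suppressed. We write $V=O_P(b)$ if $V/b$ is tight, $V=o_P(b)$ if $V/b\to0$ in probability, and ``w.h.p.'' for ``with probability tending to $1$''. Such a statement holds \textit{uniformly in $n$} if it holds for every non-random sequence $n$ in the given range. Statements of this kind pass from $\lambda$ to any law bounded by a fixed multiple of $f\,d\lambda$.

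\begin{LEM}\label{lem:basic}
As $N\to\infty$,
\[\max_{|n|\le N}|f'^{(n)}|=O_P(N\log N),\qquad\max_{|n|\le N}B_n=O_P(N^2).\]
If $|h|\le\frac12B_n(x)^{-1/2}$, then $R^n(x+h)=R^nx+h$ and $|f''^{(n)}(x+h)|\le CB_n(x)$. In particular $S(x;n,h)=hf'^{(n)}(x)+O(h^2B_n(x))$.
\end{LEM}
\begin{proof}
Outside a set of measure $O(\eta)$ we have $d(R^ix)\ge\eta/N$ for all $|i|\le N$. The integrals of $d^{-1}$ and $d^{-2}$ over $\{d\ge\eta/N\}$ are $O(\log(N/\eta))$ and $O(N/\eta)$. Now apply Markov's inequality. For the second part, each point of the orbit segment moves by at most half its distance to $\Xi$.
\end{proof}

Part (b) of the next statement is the usual mechanism of mixing by shearing \cite{SK,Koc}.

\begin{PROP}\label{prop:shear}
For $\xi=[x,r]$, let $[R^kx,s]$ be the coordinates of $T_\tau\xi$.
\begin{enumerate}
\item[(a)] If $f$ is symmetric of saddle type or of von Neumann type, the flow has the escape property.
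\item[(b)] If $|f'^{(k)}(x)|/|\tau|\to\infty$ in $\mu$-measure as $|\tau|\to\infty$, the flow is mixing.
\end{enumerate}
\end{PROP}
\begin{proof}
Write $S(h)=S(x;k,h)$ and $B=B_k(x)$. We have $k/\tau\to1/\bar f$ almost everywhere, $B=O_P(\tau^2)$, and
\begin{equation}\label{eq:curve}
T_\tau[x+h,r]=[R^kx+h,\,s-S(h)]\qquad\text{for }|h|\le\tfrac12B^{-1/2}.
\end{equation}
We use a covering fact. Suppose each point $x$ of a measurable set $E$ comes with an interval $[x,x+L(x))\subset(0,1)$, with $L>0$ measurable. Then finitely many disjoint such intervals cover $E$ up to arbitrarily small measure. Indeed, pass to a compact subset on which $L$ is bounded below, and choose intervals from left to right.

(a) In the von Neumann case $S'(0)/k\to\int g'\neq0$ by the ergodic theorem. In the symmetric case, the logarithmic parts of $f''(v)$ and $f''(R^{-1}v)$ are non-negative and add up to at least $d(v)^{-2}/C-C$. The sum of $|g''|$ is $O(B^{3/4}|k|^{1/4})$ by H\"older's inequality, and $B/|k|\to\infty$ by the ergodic theorem. The two end terms of the sum are $O_P(1)$. Hence w.h.p. $|S''|\ge B/C$ in the range \eqref{eq:curve}.

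Let $K$ be thin and $\beta>0$. There are $M\ge1$ and a compact $Y\subset X$ such that, for large $|\tau|$, all $\xi$ outside a set of measure $\beta$ are \textit{good} in this sense: $\xi,T_\tau\xi\in Y$, $|k|\ge|\tau|/M$, and either $|S'(0)|\ge B^{1/2}/M$ or $|S''|\ge B/M$ in the range \eqref{eq:curve}. Put
\[L=\kappa/(|S'(0)|+B^{1/2}),\]
with $\kappa$ small in terms of $M$ and $p_0$. Then $L\to0$ uniformly, and $|S|\le p_0$ on $[0,L]$. If $|S'(0)|\ge B^{1/2}/M$, then $|S'|\ge|S'(0)|/2\gg1/L$ on $[0,L]$. Otherwise $|S''|\gg1/L^2$ there. In both cases
\[\lambda\{h\in[0,L]:|S(h)|\le\e\}\le C'\sqrt\e\,L,\]
with $C'$ independent of $\e\in(0,1)$ and $\tau$.

Take $U$ as in \eqref{eq:thin}. For fixed $r$, let $E$ be the set of $x$ such that $\xi=[x,r]$ is good and $(\xi,T_\tau\xi)\in U$. If $x,x+h\in E$ with $0\le h\le L(x)$, then \eqref{eq:thin} and \eqref{eq:curve} give $|S(h)|<\e$ for large $|\tau|$. By the covering fact, $\lambda(E)\le C'\sqrt\e$. Since $r$ is bounded on $Y$, we get $\limsup\mu_\tau(U)\le2\beta$ for small $\e$.

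(b) Let $G\in\mathcal C$, and let $F\in\mathcal C+\mathbb R$ have zero mean, with $|F|,|G|\le1$. Given $\beta>0$, choose $t_0$ and a compact $Y$ with $\mu(Y)>1-\beta$ on which both averages $\frac1{t_0}\int_0^{t_0}F\circ T_{\pm t}\,dt$ are smaller than $\beta$ in modulus. Put $L=t_0/|S'(0)|$. Outside a set of measure $3\beta$ we have $\xi,T_\tau\xi\in Y$ and $L^2B=o(1)$, so that $S(h)=hS'(0)+o(1)$ on $[0,L]$. For such $\xi$, by \eqref{eq:curve}, the average of $G\cdot F\circ T_\tau$ over $[x,x+L)\times\{r\}$ is at most $\beta+o(1)$ in modulus. The covering fact gives $\limsup|\int G\cdot F\circ T_\tau\,d\mu|\le C_G\beta$.
\end{proof}

\section{\textbf{Shearing of a self-joining}}\label{sec:shear}
In this section the flow has the escape property, $\nu\ne\mu\otimes\mu$ is an ergodic self-joining, and $\Omega$ is as in Lemma \ref{lem:omega}.

\subsection{Periods}
Write $z=(\xi,\zeta)$, with coordinates $\xi=[x,r]$ and $\zeta=[y,s]$. Let $Z=\{r<1\}$ and $P=\nu(\,\cdot\mid Z)$. From now on probabilities refer to $P$. The variable $x$ is uniformly distributed, and the law of each $T_t\zeta$ is at most $\bar f\mu$. Define
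\[\Phi z=(T_{f(x)}\xi,\,T_{f(x)}\zeta).\]
This map preserves $P$: it is the product of the return map to the cross-section $\{r=0\}$ and the identity in $r$.

The base coordinates of $\Phi^nz$ are $R^nx$ and $R^{n'}y$ for an integer $n'=n'(z)$. By the ergodic theorem for $f$,
\begin{equation}\label{eq:nprime}
n'-n=o_P(N)\qquad\text{uniformly in }0\le n\le N.
\end{equation}

\begin{DEF}
A sequence of integers $m$ is a \textit{period}, with \textit{displacement} $\theta_m\to0$, if $R^mx=x+\theta_m$ w.h.p. A sequence $N\to\infty$ is a \textit{separated scale} if w.h.p.
\begin{equation}\label{eq:sep}
\|R^ix-x\|\ge\frac1{2N}\qquad\text{for all }0<|i|<N.
\end{equation}
\end{DEF}

A sum of two periods is a period. Put $\Delta_m(z)=f^{(m)}(x)-f^{(m)}(y)$. Whenever $R^m$ translates $x$ and $y$ by $\theta_m$, the cocycle identity gives
\begin{gather}
\Phi^mz=\big([x+\theta_m,r],\,[y+\theta_m,s+\Delta_m]\big),\label{eq:return}\\
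\Delta_m\circ\Phi^n-\Delta_m=S(x;n,\theta_m)-S(y;n',\theta_m).\label{eq:drift}
\end{gather}

\begin{LEM}[Bounded shearing]\label{lem:small}
Let $m$ and $m'$ be periods.
\begin{enumerate}
\item[(a)] If $\Delta_m=O_P(1)$ on a sequence of events, then $\Delta_m=o_P(1)$ on these events.
\item[(b)] If $R$ is a rotation and $J\theta_m\to0$, then for each $\e>0$
\[\max_{1\le i\le J}\frac1i\,\#\{1\le j\le i:\e\le|\Delta_{jm}|\le1/\e\}=o_P(1).\]
\item[(c)] If $\Delta_m$ and $\Delta_{m'}$ are $o_P(1)$, so is $\Delta_{m+m'}$.
\end{enumerate}
\end{LEM}
\begin{proof}
Take a compact $K\subset\Omega\cap Z$ with $P(K)>1-\beta$. By \eqref{eq:thin} and \eqref{eq:return}, once the displacement is small, $z\in K$ and $\Phi^mz\in K$ exclude $\e\le|\Delta_m|\le1/\e$. This proves (a), since $\Phi$ preserves $P$ and $\beta$ is arbitrary. For (b), apply also the maximal ergodic inequality to $\Phi^m$ and the indicator of $Z\setminus K$.

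In (c), w.h.p. $0<s+\Delta_m<f(y+\theta_m)$. Then \eqref{eq:return} displays the coordinates of $\Phi^mz$, and so $\Delta_{m+m'}=\Delta_m+\Delta_{m'}\circ\Phi^m$.
\end{proof}

\begin{LEM}[Unbounded shearing]\label{lem:large}
Suppose the flow is mixing. For each $\e>0$ there is $J=J(\nu,\e)$ with the following property. Let $N$ be a separated scale. Take any fixed number of periods $m$, each satisfying $\theta_m=O(1/N)$, $\Delta_m=O_P(N^{1/2})$ and
\begin{equation}\label{eq:const}
\Delta_m\circ\Phi^n-\Delta_m=o_P(1)\qquad\text{uniformly in }0\le n\le N.
\end{equation}
Then w.h.p. no $J$ of the numbers $\Delta_m$ are pairwise at distance at least $\e$. Condition \eqref{eq:const} holds whenever $\theta_mN\log N\to0$.
\end{LEM}
\begin{proof}
The last sentence follows from \eqref{eq:nprime}, \eqref{eq:drift} and Lemma \ref{lem:basic}.

Since $\nu\neq\mu\otimes\mu$, there are $G\in\mathcal C$ and $F\in\mathcal C+\mathbb R$ with $|F|,|G|\le1$, $\int F\,d\mu=0$ and $b=\int G\otimes F\,d\nu>0$. By uniform continuity and Lemma \ref{lem:basic}, for each fixed $M$,
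\begin{equation}\label{eq:shadow}
\sup\big\{|F[y+h,s+p]-F[y,s+p]|:\ |h|\le M/N,\ |p|\le N^{2/3}\big\}=o_P(1).
\end{equation}
The same holds for $G$ at $\xi$.

Let $t_0=N^{1/2}$. By the ergodic theorem for $\nu$, the average of $G(T_t\xi)F(T_t\zeta)$ over $[0,t_0]$ is $b+o_P(1)$. Apply this at $\Phi^mz$. By \eqref{eq:return} and \eqref{eq:shadow}, the average of $G(T_t\xi)F(T_{t+\Delta_m}\zeta)$ is also $b+o_P(1)$. Apply the latter statement at $\Phi^nz$ and use \eqref{eq:const}. Uniformly in $0\le n\le N$ we obtain
\begin{equation}\label{eq:corr}
\frac1{t_0}\int_{f^{(n)}(x)}^{f^{(n)}(x)+t_0}G(T_t\xi)\,F(T_{t+\Delta_m(z)}\zeta)\,dt=b+o_P(1).
\end{equation}

Let $p_1,\dots,p_J$ be chosen among the numbers $\Delta_m(z)$, and put $H=\frac1J\sum_jF\circ T_{p_j}$. The error terms below do not depend on this choice. Sum \eqref{eq:corr} over $0\le n<N/(4\bar f)$. W.h.p. the intervals of integration lie in $[0,N/2]$, and they cover each point at most $2t_0$ times. Hence
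\begin{equation}\label{eq:lower}
\frac1N\int_0^{N/2}|H(T_t\zeta)|\,dt\ge\frac b{8\bar f}-o_P(1).
\end{equation}

For an upper bound, let $[y_t,s_t]$ be the coordinates of $T_t\zeta$. Call $t$ \textit{regular} if $y_t$ satisfies \eqref{eq:sep}, if $s_t<f(y_t+h)$ for $|h|\le1/N$, and if the supremum \eqref{eq:shadow} at $T_t\zeta$, with $M=1$, is below a threshold tending slowly to $0$. The law of $T_t\zeta$ is at most $\bar f\mu$, so the irregular $t\in[0,N/2]$ have measure $o_P(N)$. On the set of regular $t$ and $|h|<1/(4N)$, the map $(t,h)\mapsto[y_t+h,s_t]$ is injective and preserves area. Therefore
\begin{equation}\label{eq:upper}
\frac1N\int_0^{N/2}|H(T_t\zeta)|\,dt\le2\bar f\,\|H\|_{L^1(\mu)}+o_P(1).
\end{equation}
If the $p_j$ are pairwise at distance at least $\e$, then
\[\|H\|_{L^2(\mu)}^2\le\frac1J+\frac2J\sum_{i=1}^J\ \sup_{|t|\ge i\e}\Big|\int F\cdot F\circ T_t\,d\mu\Big|.\]
By mixing, the right side tends to $0$ as $J\to\infty$. For large $J$ this is incompatible with \eqref{eq:lower} and \eqref{eq:upper}.
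\end{proof}

\begin{COR}\label{cor:cyl}
Suppose the flow is mixing. Let $q\to\infty$ be a period with displacement $\theta=o(1/q)$, such that $f'^{(q)}=-Aq\log q+O_P(q)$ and $\Delta_q=O_P(\log q)$. If some separated scale $N\ge\log^2q$ satisfies $\theta N\log N\to0$, then $\Delta_q=o_P(1)$.
\end{COR}
\begin{proof}
For fixed $j$, Lemma \ref{lem:basic} gives $f^{(jq)}=jf^{(q)}-\binom j2A\theta q\log q+o_P(1)$. Subtracting the values at $x$ and $y$ gives $\Delta_{jq}=j\Delta_q+o_P(1)$. Lemma \ref{lem:large}, applied to $q,2q,\dots,Jq$, shows that $|\Delta_q|\le2\e$ w.h.p.
\end{proof}

\subsection{A criterion for off-diagonal joinings}
\begin{DEF}
The joining $\nu$ is \textit{close at scale $N$} if $N$ is a separated scale and there are measurable functions $k=o_P(N)$ and $\delta=o_P(1/N)$ such that $y=R^k(x+\delta)$ w.h.p.
\end{DEF}

\begin{LEM}\label{lem:close}
Let $\nu$ be close at scale $N$. Uniformly in $0\le n\le N$, w.h.p. $\delta\circ\Phi^n=\delta$ and $k\circ\Phi^n=k+n'-n$. For every period $m=O(N)$ with $\theta_m=O(1/N)$,
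\begin{equation}\label{eq:linear}
-\Delta_m=\delta f'^{(m)}(x)+\theta_mf'^{(k)}(x)+N(|\delta|+|\theta_m|)\,o_P(1).
\end{equation}
\end{LEM}
\begin{proof}
Put $k_1=k+n'-n$, $k_2=k\circ\Phi^n$ and $y_n=R^{n'}y$. By Lemma \ref{lem:basic}, w.h.p. $R^{-k_1}y_n=R^nx+\delta$. Also $R^{-k_2}y_n=R^nx+\delta\circ\Phi^n$ w.h.p. Lemma \ref{lem:basic} at $y_n$ now gives $R^{k_1-k_2}y_n=y_n+o_P(1/N)$. Since $y_n$ satisfies \eqref{eq:sep} w.h.p., we get $k_1=k_2$, and the first claim follows.

For the second, w.h.p. $-\Delta_m=S(x;m,\delta)+S(x+\delta;k,\theta_m)$. Expand both terms by Lemma \ref{lem:basic}, using $B_m(x)=O_P(N^2)$ and $B_k(x)=o_P(N^2)$.
\end{proof}

\begin{PROP}\label{prop:criterion}
Let $\nu$ be close at scale $N$. Assume that
\begin{enumerate}
\item[(i)] $\delta f'^{(n)}(x)=o_P(1)$ uniformly in $0\le n\le N$;
\item[(ii)] $\Delta_m=o_P(1)$ for some period $0<m\le N$ with $|\theta_m|\asymp1/N$.
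\end{enumerate}
Then $\nu$ is off-diagonal.
\end{PROP}
\begin{proof}
By (i), (ii) and \eqref{eq:linear}, $f'^{(k)}(x)=o_P(N)$. Put $\tau=f^{(k)}(x+\delta)+s-r$, so that $\zeta=T_\tau[x+\delta,r]$. Lemma \ref{lem:basic} gives, simultaneously for all $|h|\le1/N$,
\begin{equation}\label{eq:flat}
T_\tau[x+h,r]=[y+h-\delta,\ s+o_P(1)].
\end{equation}
By Lemma \ref{lem:close}, the cocycle identity and (i), uniformly in $0\le n\le N$ we have w.h.p.
\begin{equation}\label{eq:tau}
\tau\circ\Phi^n-\tau=-S(x;n,\delta)=o_P(1).
\end{equation}

Suppose $\nu$ is not off-diagonal. By ergodicity, the set of pairs on a common orbit is then $\nu$-null. Take a compact $K\subset\Omega\cap Z$ that contains no such pair and has $P(K)>0.9$. The set $K'=\bigcup_{0\le t\le1}(T_t\times T_t)K\subset\Omega$ is thin. Choose an open $U'\supset K'$ with
\begin{equation}\label{eq:small}
\limsup_{|t|\to\infty}\mu_t(U')<\frac1{4\bar f},
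\end{equation}
and an open $U\supset K$ with $(T_t\times T_t)U\subset U'$ for $0\le t\le1$.

Call $n\in[0,N)$ \textit{good} for $z$ if $R^nx$ satisfies \eqref{eq:sep} and
\[\big([v,r],T_{\tau(z)}[v,r]\big)\in U\quad\text{for almost all $v$ with }\|v-R^nx\|<\tfrac1{4N}.\]
Apply \eqref{eq:flat} at $\Phi^nz$ and use \eqref{eq:tau}. Since $\Phi^nz\in K$ with probability $P(K)$, each $n$ is good with probability at least $0.9-o(1)$. By Markov's inequality we can pick, along the sequence, points $z\in K$ with $\delta(z)\to0$ for which at least half of the $n$ are good. The corresponding intervals of $v$ are disjoint and have total length at least $1/4$. Flowing them for time $1$ gives $\mu_{\tau(z)}(U')\ge1/(4\bar f)$.

By \eqref{eq:small}, the numbers $\tau(z)$ are bounded. Since $\zeta=T_\tau[x+\delta,r]$, any limit of the chosen points is a pair in $K$ on a common orbit. This is a contradiction.
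\end{proof}

\section{\textbf{The case of rotations}}\label{sec:rot}
Let $Rx=x+\alpha$. Replacing $x$ by $-x$ if necessary, assume $A=A_--A_+\ge0$. Let $p_l/q_l$ be the convergents of $\alpha$. Along a sequence of indices $l\to\infty$ we write
\[q=q_l,\qquad \theta=q_l\alpha-p_l,\qquad q_-=q_{l-1},\qquad\theta_-=q_{l-1}\alpha-p_{l-1}.\]
Recall that $\theta\theta_-<0$, $|\theta|<|\theta_-|$, $\frac1{2q}<|\theta_-|<\frac1q$ and $q\theta_--q_-\theta=\pm1$. The gaps of an orbit segment of length $q$ lie between $\frac1{2q}$ and $\frac2q$. In particular $q$ is a separated scale. The Denjoy--Koksma inequality states that $|\phi^{(q)}-q\int\phi|\le\operatorname{Var}\phi$.

The next lemma is essentially known. The Fourier argument is from \cite{ALMN}, the distribution of cotangent sums is a form of Boole's identity, and mixing for every $\alpha$ is due to Kochergin \cite{Koc}. We give proofs for our class of roofs.

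\begin{LEM}\label{lem:sums}
\begin{enumerate}
\item[(a)] $f^{(q)}=q\bar f+O_P(\log q)$ and $f'^{(q)}=-Aq\log q+O_P(q)$.
\item[(b)] If $A=0$, then $f^{(q)}=q\bar f+O_P(1)$, and $f'^{(n)}=O_P(n)$ uniformly in $n\geq1$.
\item[(c)] If $A>0$, the flow is mixing.
\end{enumerate}
\end{LEM}
\begin{proof}
(a) Replace $f$ and $f'$ by $0$ on $\{d<\eta/q\}$. This changes the sums on a set of measure at most $2\eta$. The new functions have variations $O_\eta(\log q)$ and $O_\eta(q)$, and integrals $\bar f+O_\eta(q^{-1}\log q)$ and $-A\log q+O_\eta(1)$. Apply Denjoy--Koksma.

(b) Let $\chi(x)=\cot\pi x$. For $t>0$, the function $\exp(-it\chi^{(n)}/n)$ extends to a bounded periodic holomorphic function on the upper half-plane, with limit $e^{-t}$ at $i\infty$. So its integral over $\T$ is $e^{-t}$, and $\chi^{(n)}/n$ has the standard Cauchy law. For any $A$,
\begin{equation}\label{eq:cot}
f'(x)=-\pi A_+\chi(x)-A/x+\text{an integrable function}.
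\end{equation}
For $A=0$ this gives the second claim.

Moreover, $f-A_+f_0$ then has bounded variation, where $f_0=-\log(2\sin\pi x)$. We have
\[\|f_0^{(q)}\|_2^2=\sum_{n\ne0}\frac{\sin^2\pi n\theta}{4n^2\sin^2\pi n\alpha}.\]
The terms with $|n|<q$ contribute $O(\theta^2\sum\|n\alpha\|^{-2})=O(1)$. Those with $jq\le|n|<(j+1)q$ contribute $O\big((jq)^{-2}\sum\min(q,\|n\alpha\|^{-1})^2\big)=O(j^{-2})$. This gives the first claim.

(c) We check Proposition \ref{prop:shear}(b). Birkhoff averages of $1/x$ tend to infinity almost everywhere. By \eqref{eq:cot}, it suffices to show that $\chi^{(k)}(x)=O_P(N)$, where $N=\lceil|\tau|\rceil+1\ge|k|$. Let $E_M$ be the set of $x$ such that $|\chi^{(i)}(x)|\le MN$ for all but at most $N/4$ of the integers $|i|\le2N$. By the Cauchy law and Markov's inequality, $\lambda(E_M)\ge1-C/M$. If $x$ and $R^kx$ lie in $E_M$, then for a suitable $0\le i\le N$,
\[|\chi^{(k)}(x)|=|\chi^{(k+i)}(x)-\chi^{(i)}(R^kx)|\le2MN.\]
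Both $\xi$ and $T_\tau\xi$ have law $\mu$, so the claim follows.
\end{proof}

If $f$ is not continuous on $\T$, the flow thus has the escape property, by Proposition \ref{prop:shear} and Lemma \ref{lem:escape}. Fix an ergodic self-joining $\nu\ne\mu\otimes\mu$. Lemmas \ref{lem:sums}(b) and \ref{lem:small}(a) give
\begin{equation}\label{eq:sym}
\Delta_{q_l}=o_P(1)\quad\text{as }l\to\infty,\qquad\text{if }A=0.
\end{equation}
In Steps 1 and 2 we assume $A_->0$.

\subsection{Step 1}
We first find periods that move both points horizontally without a relative shift. Put $v(x)=\min_{0\le i<q}\{x+i\alpha\}\le2/q$.

\begin{LEM}\label{lem:step1}
There is a sequence of indices $l$ along which the following hold.
\begin{enumerate}
\item[(a)] $\Delta_q=o_P(q|\theta|)$.
\item[(b)] For each $\eta>0$ there is a period $m$ with $\theta_m=-h$, where $0<h\le\eta/q$ and $h\asymp_\eta1/q$, with this property. For each fixed $j\geq0$, uniformly in $0\le n\le2q$, we have $\Delta_{jm}\circ\Phi^n=o_P(1)$ on the event $\{v(x)\ge(j+1)h\}$.
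\end{enumerate}
\end{LEM}
\begin{proof}
\textit{Case 1: $\alpha$ has bounded partial quotients.} It suffices to find a sequence along which $\Delta_{q_l}$ and $\Delta_{q_{l+1}}$ are $o_P(1)$. Then (a) holds since $q|\theta|\asymp1$. By Lemma \ref{lem:small}(c), $\Delta_{jq_{l+D}}=o_P(1)$ for all fixed $j,D\ge0$. So (b) holds with $m=q_{l+D}$ or $q_{l+D+1}$, for a large $D$.

If $A=0$, use \eqref{eq:sym}. Let $A>0$, fix $\e>0$, and take $J$ from Lemma \ref{lem:large}. Fix $D$ and $e\in\{0,1\}$, and let $L\to\infty$. Put $N=q_L$ and $m_i=q_{(i+1)L+e}$ for $1\le i\le D$. The ratios of consecutive terms of $N,m_1,\dots,m_D$ are exponentially large in $L$, while $\log m_D=O(L)$. Hence every sum $m$ of distinct $m_i$ is a period with $\theta_mN\log N\to0$. If $m_i$ is its largest term, then by Lemma \ref{lem:basic}
\[f^{(m)}(x)-f^{(m_i)}(x)-f^{(m-m_i)}(x)=S(x;m-m_i,\theta_{m_i})=o_P(1).\]
So $\Delta_m$ is the sum of the corresponding $\Delta_{m_i}$, up to $o_P(1)$, and it is $O_P(L)$ by Lemma \ref{lem:sums}(a).

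If $J$ of the $\Delta_{m_i}$ exceed $2\e$, their partial sums are pairwise more than $2\e$ apart. Lemma \ref{lem:large} excludes this w.h.p., and likewise for values below $-2\e$. Thus $\sum_{i,e}P(|\Delta_{m_i}|>2\e)\le4J+o(1)$. For each large $L$ and some $i$, this probability is at most $5J/D$ for both values of $e$. Since $J$ does not depend on $D$, a diagonal argument gives the required sequence.

\textit{Case 2: the partial quotients are unbounded.} Take the indices $l$ for which the partial quotient $\lfloor q_{l+1}/q_l\rfloor$ exceeds all earlier ones. Then $a:=1/(q|\theta|)\to\infty$, and $q_{i+1}/q_i\le a+1$ for $i\le l$.

We have $\Delta_q=o_P(1)$. For $A=0$ this is \eqref{eq:sym}. For $A>0$ it follows from Corollary \ref{cor:cyl}: take $N=q$ if $a\ge\log^2q$, and otherwise take for $N$ a denominator in $[q^{1/3},q^{1/2}]$.

We now study $\Delta_{jq}$ for $|j|\le a$. Choose $0\le k_0<q$ with $k_0p_l\equiv\lfloor qy\rfloor-\lfloor qx\rfloor\pmod q$. Then
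\[y=x+k_0\alpha+u,\qquad qu=\{qy\}-\{qx\}-k_0\theta,\qquad|k_0\theta|\le1/a.\]
Let $\Lambda=f^{(q)}$ and
\[\phi(h)=\Lambda(x+h)-\Lambda(y+h)=\Lambda(x+h)-\Lambda(x+u+h)-S(x+u+h;k_0,\theta).\]
Thus $\Delta_{(j+1)q}-\Delta_{jq}=\phi(j\theta)$.

Fix $\beta>0$. Call $h$ \textit{admissible} if $\{qx\}$, $\{qy\}$, $\{qx\}+qh$ and $\{qy\}+qh$ all lie in $[\beta,1-\beta]$. If $\|qw\|\ge\beta/2$, the first $q$ iterates of $w$ stay $\beta/(3q)$ away from $0$. Then $B_q(w)=O_\beta(q^2)$ and $g''^{(q)}(w)=O_\beta(q^{3/2})$. One of these iterates lies in $(0,2/q)$, so $\Lambda''(w)\ge A_-q^2/5$. By the mean value theorem there is $M=M(\beta)\ge1$ such that, for admissible $h$,
\begin{equation}\label{eq:phi}
|\phi'(h)|\le Mq^2(|u|+|\theta|),\qquad |\phi'(h)|\ge q^2|u|/M\ \text{ if }|u|\ge M|\theta|.
\end{equation}
Put $b=q^2|\theta|(|u|+|\theta|)$, so that $a^{-2}\le b\le3/a$. If $j\theta$ is admissible, then
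\begin{equation}\label{eq:quad}
|\Delta_{jq}-j\Delta_q|\le Mbj^2.
\end{equation}

Let $j_0=\min(|\Delta_q|^{-1},b^{-1/2})$. Then $j_0\le a$, and $j_0\to\infty$ in probability. On the event $\{qx\},\{qy\}\in[2\beta,1-2\beta]$, define
\[\psi(t)=j_0\int_0^t\phi(t'j_0\theta)\,dt',\qquad0\le t\le\beta.\]
By \eqref{eq:phi}, $|\psi''|\le M$ and $\psi(j/j_0)=\Delta_{jq}+o(1)$. Also $\psi(0)=0$ and $|\psi'(0)|=j_0|\Delta_q|\le1$. The functions $\psi$ are therefore uniformly Lipschitz, and Lemma \ref{lem:small}(b) gives $\sup|\psi|=o_P(1)$. Since $|\psi''|\le M$, also $\sup|\psi'|=o_P(1)$.

It follows that $j_0\Delta_q=o_P(1)$, so $j_0=b^{-1/2}$ w.h.p. If $|u|\ge M|\theta|$, then \eqref{eq:phi} gives $|\psi''|\ge1/(2M)$ on $[0,\beta]$, which is incompatible with $\psi'$ being small. So w.h.p. on our event $|u|<M|\theta|$ and $j_0\asymp a$. As $\beta$ is arbitrary, we conclude that $u=O_P(\theta)$ and $a\Delta_q=o_P(1)$. This proves (a).

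For (b), take $m=\pm\lfloor\eta a\rfloor q$, with the sign that makes $\theta_m=-h$ negative. Then $qh\to\eta$. Since $\{qy\}-\{qx\}=o_P(1)$ and $b=O_P(a^{-2})$, \eqref{eq:quad} shows that $\Delta_{jm}=O_P(1)$ on the event $\{qx\}\ge jqh+\eta/2$. By Lemma \ref{lem:small}(a) it is $o_P(1)$ there. Finally, $qv(x)$ and $\{q(x+n\alpha)\}$, for $0\le n\le2q$, both equal $\{qx\}+o_P(1)$. This gives (b).
\end{proof}

\subsection{Step 2}
Second differences of Birkhoff sums detect passages near the singularity. They force the two points to make these passages together.

\begin{LEM}\label{lem:step2}
Along the sequence of Lemma \ref{lem:step1}, $\nu$ is close at scale $q$.
\end{LEM}
\begin{proof}
Fix a small $\eta>0$ and take $m,h$ from Lemma \ref{lem:step1}(b). Let $v(x)=\{x+i_0\alpha\}$ with $0\le i_0<q$. With probability at least $1-4\eta$ we have $v(x)\ge4h$. Then $v(x)-jh\in[3h,4h)$ for some $j\ge1$. Let $n_1\le i_0<n_2$ be consecutive terms of the sequence $(\lfloor i\eta q\rfloor)_{i\ge0}$. There are boundedly many possibilities for $j,n_1,n_2$.

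Put $\varphi(w)=f(w+h)-2f(w)+f(w-h)$. Write \eqref{eq:drift} for the periods $(j-1)m$, $jm$, $(j+1)m$ and the times $n_1,n_2$. Subtract the two times and take the second difference in $j$. Lemma \ref{lem:step1}(b) gives
\begin{equation}\label{eq:second}
\sum_{n_1\le i<n_2}\varphi(x+i\alpha-jh)=\sum_{n_1'\le i<n_2'}\varphi(y+i\alpha-jh)+o_P(1).
\end{equation}
We have $|\varphi(w)|\le Ch^2\|w\|^{-2}$ when $\|w\|\ge2h$. W.h.p. the points in each sum are $\frac1{2q}$-separated. The term $i=i_0$ on the left is at least $A_-/25-o(1)$, and the other terms add up to $O(\eta^2)$.

If all points on the right were at distance at least $Mh$ from $0$, the right sum would be $O(M^{-2}+\eta^2)$. For a large constant $M=M(f)$ and all small $\eta$, this contradicts \eqref{eq:second}. So $\|y+i_1\alpha-jh\|<Mh$ for some $n_1'\le i_1<n_2'$. By \eqref{eq:nprime}, with probability at least $1-4\eta-o(1)$,
\[y=x+(i_0-i_1)\alpha+\delta,\qquad|i_0-i_1|\le2\eta q,\qquad|\delta|\le(M+4)\eta/q.\]
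Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Step 3}
It remains to check the criterion.

\begin{proof}[Proof of Theorem \ref{thm:rot}]
When $f$ is not continuous on $\T$, the flow is weakly mixing. By Proposition \ref{prop:ryz}, it then suffices to show that $\nu$ is off-diagonal. We apply Proposition \ref{prop:criterion} with $N=q$ and $m=q_-$. If $A=0$, conditions (i) and (ii) follow from Lemma \ref{lem:sums}(b) and \eqref{eq:sym}, as soon as $\nu$ is close at scale $q$.

\textit{Case 1: $A_-=A_+>0$.} Closeness is Lemma \ref{lem:step2}.

\textit{Case 2: $A_-=A_+=0$.} Write $f=c\{x\}+g_0$, with $g_0$ absolutely continuous on $\T$. Then $g_0^{(q)}-q\int g_0\to0$ uniformly. To see this, approximate $g_0$ in variation by trigonometric polynomials and use Denjoy--Koksma.

If $c=0$, then $T_{q\bar f}\to\Id$. The continuous injective homomorphism $t\mapsto T_t$ into the centralizer, a Polish group, is then not a homeomorphism. By the open mapping theorem it is not onto, and the minimal self-joining property fails.

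Let $c\neq0$ and $u=y-x$. Then $\Delta_q\in-cqu+c\mathbb Z+o(1)$, and likewise for $q_-$. By \eqref{eq:sym}, $qu=n+e$ and $q_-u=n_-+e_-$, with integers $n,n_-$ and with $e,e_-=o_P(1)$. Hence
\[\pm u=(n\theta_--n_-\theta)+(e\theta_--e_-\theta).\]
The second bracket is $o_P(1/q)$. The first is congruent modulo $1$ to $k\alpha$, where $k=nq_--n_-q=e_-q-eq_-=o_P(q)$. So $\nu$ is close at scale $q$.

\textit{Case 3: $A>0$.} By Lemma \ref{lem:step2}, $\nu$ is close at scale $q$. Combine \eqref{eq:linear} for the period $q$ with Lemmas \ref{lem:sums}(a) and \ref{lem:step1}(a):
\[\delta\,\big(Aq\log q+O_P(q)\big)=\theta f'^{(k)}(x)+o_P(q|\theta|).\]
By Lemma \ref{lem:basic}, $f'^{(k)}(x)=o_P(q\log q)$. Hence $\delta=o_P(\theta)$, and then $f'^{(k)}(x)=(\delta/\theta)Aq\log q+o_P(q)$. Insert this in \eqref{eq:linear} for the period $jq_-$, with $j$ fixed:
\[\Delta_{jq_-}=j\omega\delta+o_P(1),\qquad\omega=A\big(q_-\log q_-+|\theta_-/\theta|\,q\log q\big).\]
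Here $Aq\log q\le\omega\le C|\theta|^{-1}\log q$, so $\omega\delta=o_P(\log q)$. Since $\delta\circ\Phi^n=\delta$ w.h.p., condition \eqref{eq:const} holds with $N=q$. Lemma \ref{lem:large}, applied to $q_-,2q_-,\dots,Jq_-$, gives $\omega\delta=o_P(1)$. This yields (ii). It also yields $\delta q\log q=o_P(1)$, which gives (i) by Lemma \ref{lem:basic}.
\end{proof}

\section{\textbf{The case of interval exchanges}}\label{sec:iet}
\begin{DEF}
A \textit{cylinder} $(I,q,\theta)$ consists of an open interval $I$, a height $q$ and a number $\theta$ such that the floors $R^iI$, $0\le i<q$, are disjoint and avoid $\Xi$, and $R^q$ translates $I$ by $\theta$. Its \textit{defect} is $\max(1-q|I|,\,q|\theta|)$. For $x\in R^iI$, the \textit{level} of $x$ is $i$ and its \textit{position} is $w(x)=R^{-i}x$.
\end{DEF}

If the defects tend to $0$, then $q$ is a period with displacement $\theta$. It is also a separated scale: w.h.p. $x$ and $R^ix$, for $0<|i|<q$, lie in different floors at positions differing by at most $|\theta|$.

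Let $E_q(r)$ be the supremum of $\big|\#(O\cap I)-\#O\cdot|I|\big|$ over orbit segments $O$ of length at most $q$ and intervals $I$ of length at most $r$. Put
\[\mathcal D(q)=\frac1q\int_{1/q}^1E_q(r)\,\frac{dr}{r^2}.\]
By monotonicity, $E_q(r)\le2qr\mathcal D(q)$ for $1/q\le r\le1/2$. Cutting orbit segments into pieces, we deduce that $\mathcal D(q')\le C_M\mathcal D(q)$ when $2\le q\le q'\le Mq$.

\subsection{Step 1}
We produce two nested cylinders at scales where $\mathcal D$ is bounded. The bound on $\mathcal D$ is a version of the cancellation estimate of \cite{U11}. Part (a) below is due to Ulcigrai \cite{U07} and Ravotti \cite{Rav}; we derive it for our class of roofs.

\begin{PROP}\label{prop:rauzy}
Almost every IET $R$ is ergodic and has the following properties.
\begin{enumerate}
\item[(a)] The special flow under every asymmetric roof is mixing.
\item[(b)] For every sequence $Q\to\infty$ there are cylinders with defects tending to $0$ and heights in $[Q^{1/4},Q^{3/4}]$.
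\item[(c)] There is $C$ with this property. For all integers $a\ge3$ and all $0<\e<1/4$, there are cylinders $(I,q,\theta)$ and $(I',q',\theta')$, with $q$ arbitrarily large and defects at most $C/a$ and $C\e$, such that
\begin{gather*}
\mathcal D(q)\le C,\qquad|q'-aq|\le Cq,\qquad(1-2\e)\theta\le|I'|\le\theta,\qquad|\theta'|\le\e\theta,\\
I'+j\theta\subset I\quad\text{for }0\le j\le a-2.
\end{gather*}
\end{enumerate}
\end{PROP}
\begin{proof}
We use these standard facts on Rauzy--Veech induction \cite{Rau,Vee,Zor}.
\begin{itemize}
\item Almost every IET is ergodic. Each Rauzy class contains a \textit{standard} permutation, one that swaps the first and last intervals, and a loop $\gamma$ at it with positive matrix.
\item The natural extension, on zippered rectangles, is conservative and ergodic for an invariant measure in the Lebesgue class. Given the permutation, the forward path depends only on the lengths, and the backward path only on the suspension data.
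\item The set $Y$ of points whose path runs through $\gamma$ just before and just after time $0$ has finite positive measure. The logarithm of the norm of its first return matrix is integrable.
\end{itemize}

At the $l$-th visit to $Y$ the circle is partitioned into Rokhlin towers, which we call the towers of \textit{order} $l$. Let $H_l$ be their maximal height. Since $\gamma$ is positive, all heights are $\asymp H_l$ and all widths are $\asymp1/H_l$. Let $b_l$ be the norm of the matrix from visit $l$ to visit $l+1$, and let $b_0=H_1$. By the ergodic theorem, $b_l=e^{o(l)}$ and $\frac1l\log H_l$ has a finite positive limit.

Between visits $j$ and $l$ the path contains at least $(l-j)/C-1$ disjoint copies of $\gamma$. Each copy at least doubles the minimal height, and contracts the Hilbert metric by a fixed factor. So there is $\kappa>0$ such that, for $j\le l$, we have $H_j\le Ce^{-2\kappa(l-j)}H_l$ and
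\begin{equation}\label{eq:hilbert}
\big|\#(O\cap F)-\#O\cdot|F|\big|\le Ce^{-\kappa(l-j)}H_l/H_j
\end{equation}
for every full passage $O$ through a tower of order $l$ and every floor $F$ of order $j$. Indeed, the vector of visit numbers and the vector of widths of order $j$ lie in a cone of exponentially small Hilbert diameter. Their scalar products with the vector of heights of order $j$ are $\#O$ and $1$. For bounded $l-j$ the estimate is trivial.

Put $M_n=\max_{0\le l<n}b_le^{-\kappa(n-l)/4}$, and fix $j\le n$. An orbit segment of length at most $H_n$ splits into $O(1)$ passages of order $n$, then $O(b_l)$ passages of each order $j\le l<n$, and two partial passages of order $j$. By \eqref{eq:hilbert}, its error on a floor of order $j$ is at most $CM_ne^{-\kappa(n-j)}H_n/H_j$.

An interval of length at most $r$ splits into $O(b_{j-1})$ floors of each order $j\le n$ with $rH_j\ge1/C$, and two parts of floors of order $n$. Hence
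\[E_{H_n}(r)\le C+CM_n^2\sum_{j\le n,\ rH_j\ge1/C}e^{-\kappa(n-j)/2}\,\frac{H_n}{H_j}.\]
Integrating, we get for $0<\rho<1$
\begin{equation}\label{eq:disc}
\int_\rho^1E_{H_n}(r)\frac{dr}{r^2}\le\frac C\rho+CM_n^2H_n\sum_{j\le n}e^{-\kappa(n-j)/2}\min\Big(1,\frac1{\rho H_j}\Big).
\end{equation}
In particular $\mathcal D(H_n)\le CM_n^2$.

(a) We check Proposition \ref{prop:shear}(b). Fix $\e>0$, put $\rho=|\tau|^{\e-1}$, and take the least $n$ with $H_n\ge|\tau|+2$. Then $H_n=|\tau|^{1+o(1)}$ and $M_n=|\tau|^{o(1)}$. Splitting the sum at $j=(1-\e/2)n$ shows that \eqref{eq:disc} is $o(|\tau|)$. Integrating by parts at each end, we see that the points with $d\ge\rho$ contribute $-Ak\log(1/\rho)+O_P(|\tau|)$ to $f'^{(k)}(x)$. By the proof of Lemma \ref{lem:basic}, the other points contribute $\e\,O_P(|\tau|\log|\tau|)$, with a limiting tail bound independent of $\e$. So $f'^{(k)}(x)/(k\log|\tau|)\to-A$ in measure.

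(c) Consider the induced IET $R_0$ obtained one loop $\gamma$ after visit $n$. Its permutation is standard and its heights lie in $[H_n,CH_n]$. Let its first and last intervals have lengths $\lambda_1,\lambda_2$ and heights $q,q_*$, and let the others have total length $\lambda_0$. Then $R_0$ translates the first interval by $\theta=\lambda_0+\lambda_2$ and the last by $-\lambda_0-\lambda_1$. Impose the non-empty open condition
\begin{equation}\label{eq:open}
\lambda_0<\e\theta,\qquad\theta':=(a-1)\theta-\lambda_0-\lambda_1\in(-\e\theta,0).
\end{equation}
Take $I=(0,\lambda_1)$ and $I'=(\e\theta,(1-\e)\theta)$. The intervals $I'+j\theta$ lie in $I$ for $0\le j\le a-2$, and $I'+(a-1)\theta$ lies in the last interval. So $R_0^a$ translates $I'$ by $\theta'$. We obtain two cylinders, with $q'=(a-1)q+q_*$. The bounds on the defects follow from $\lambda_1q+\lambda_2q_*+O(\lambda_0q)=1$.

On $Y$, the quantity $\sup_{i\ge1}b_{-i}e^{-\kappa i/4}$, formed with the return matrices of the past, is almost everywhere finite and depends only on the backward path. Fix $M$ such that it is at most $M$ on a set of positive measure. Condition \eqref{eq:open} depends only on the lengths. So the two conditions hold together on a set of positive measure, for all $a$ and $\e$. It suffices to treat rational $\e$. By the ergodic theorem, for almost every $R$, the set of $n$ at which $M_n\le M$ and \eqref{eq:open} holds has positive density. This proves (c).

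(b) This follows from the same positive density and the convergence of $\frac1n\log H_n$, on letting $a\to\infty$ slowly.
\end{proof}

\subsection{Step 2}
Fix $R$ as in Proposition \ref{prop:rauzy} and $f$ as in Theorem \ref{thm:iet}. The flow has the escape property. Fix an ergodic self-joining $\nu\neq\mu\otimes\mu$. We show that the two points of a typical pair have almost the same position in a cylinder.

\begin{LEM}\label{lem:deriv}
Let $q\to\infty$ with $\mathcal D(q)=O(1)$, and let $\eta>0$. If $0\le n\le q$ and $d(R^iv)\ge\eta/q$ for $0\le i<n$, then
\[f'^{(n)}(v)=-An\log q+O_\eta(q).\]
If moreover $n=q$ and $q$ is large, then $f''^{(q)}(v)\ge q^2/C$.
\end{LEM}
\begin{proof}
Fix an end of a component of $\T\setminus\Xi$. Let $\mathcal N(r)$ count the points of the segment in this component within distance $r$ of the end. Then $\mathcal N(r)=0$ for $r<\eta/q$, and $\mathcal N(r)\le C(qr+1)$. Also $|\mathcal N(r)-nr|\le E_q(r)$ up to the length of the component. Integration by parts shows that the reciprocal distances to the end add up to $n\log q+O_\eta(q)$. It also gives $g'^{(n)}(v)=O_\eta(q)$ and $g''^{(n)}(v)=O_\eta(q^{3/2})$. This proves the first claim.

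If $n=q$ and $\mathcal N(M/q)=0$, then $\log M\le\mathcal D(q)$. So some point of the segment is within $C/q$ of a singular end, which gives the second claim.
\end{proof}

\begin{LEM}\label{lem:position}
Let $(I,q,\theta)$ be cylinders with $q\to\infty$, defects tending to $0$, and $\mathcal D(q)=O(1)$. Then $\Delta_q=o_P(1)$ and $w(x)-w(y)=o_P(1/q)$.
\end{LEM}
\begin{proof}
Let $\Lambda=f^{(q)}$. Lemma \ref{lem:deriv} applies at all points of $I$ at distance at least $\eta/q$ from its endpoints. Since $\Lambda(R^iw)=\Lambda(w)+S(w;i,\theta)$, it gives
\begin{equation}\label{eq:position}
\Delta_q=\Lambda(w(x))-\Lambda(w(y))+o_P(1+|A|\log q).
\end{equation}
It also gives $\Delta_q=O_P(1+|A|\log q)$. Hence $\Delta_q=o_P(1)$: for $A=0$ by Lemma \ref{lem:small}(a), and for $A\neq0$ by Corollary \ref{cor:cyl} and Proposition \ref{prop:rauzy}(a),(b).

If $A\ne0$, then \eqref{eq:position} reads $\Delta_q=-A(w(x)-w(y))\,q\log q+o_P(\log q)$, and we are done.

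Let $A=0$ and fix $\eta>0$. Put $n=q\lfloor\eta/(q|\theta|)\rfloor$ and $h=n\theta/q$, so that $q|h|\to\eta$. Work on the event that $w(x)$ and $w(y)$ are at least $3\eta/q$ away from the endpoints of $I$. By \eqref{eq:nprime}, the base coordinates of $\Phi^nz$ have positions $w(x)+h$ and $w(y)+h+o_P(1/q)$. Apply \eqref{eq:position} at $z$ and at $\Phi^nz$, and use $\Lambda'=O_\eta(q)$:
\[\Lambda(w(x)+h)-\Lambda(w(y)+h)-\Lambda(w(x))+\Lambda(w(y))=o_P(1).\]
The modulus of the left side is at least $q^2|h|\,|w(x)-w(y)|/C$. As $\eta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Step 3}
The position in the first cylinder determines the level in the second, up to a small error.

\begin{proof}[Proof of Theorem \ref{thm:iet}]
Take the cylinders of Proposition \ref{prop:rauzy}(c). Let $w,w'$ denote positions in the first and second cylinder. Put $\delta=w'(y)-w'(x)$, and let $k$ be the level of $y$ minus the level of $x$ in the second cylinder. Then $y=R^k(x+\delta)$ whenever both points lie in that cylinder.

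First fix $a$, and let $\e\to0$ and $q\to\infty$. Then $\mathcal D(q')=O_a(1)$. Lemmas \ref{lem:deriv} and \ref{lem:position}, applied to the second cylinder, give
\begin{equation}\label{eq:outer}
\Delta_{q'}=o_P(1),\qquad\delta=o_P(1/q'),\qquad f'^{(q')}(x)=(-A+o_P(1))\,q'\log q'.
\end{equation}
If $A=0$ they also give
\begin{equation}\label{eq:outersym}
\delta f'^{(n)}(x)=o_P(1)\qquad\text{uniformly in }0\le n\le q'.
\end{equation}
For each $a$ pick a term far enough in this sequence. Then \eqref{eq:outer}, \eqref{eq:outersym} and $\e\to0$ remain true along the resulting sequence indexed by $a\to\infty$.

Along this sequence Lemma \ref{lem:position} applies to the first cylinder too, because the bound on $\mathcal D(q)$ does not depend on $a$. So $\Delta_q=o_P(1)$ and $w(x)-w(y)=o_P(1/q)=o_P(a\theta)$. W.h.p. the level of $x$ in the second cylinder is $jq+i$, with $0\le j\le a-2$ and $0\le i<q$, and then $w(x)=w'(x)+j\theta$. The same holds for $y$. The two values of $j$ thus differ by $o_P(a)$, so $k=o_P(q')$. Therefore $\nu$ is close at scale $q'$.

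We apply Proposition \ref{prop:criterion} with $N=q'$ and $m=q$. Condition (ii) holds since $q'\theta\to1$. If $A=0$, condition (i) is \eqref{eq:outersym}. If $A\ne0$, write \eqref{eq:linear} for $q$ and for $q'$, and eliminate $f'^{(k)}(x)$:
\[\delta\Big(f'^{(q')}(x)-\frac{\theta'}\theta f'^{(q)}(x)\Big)=o_P(1).\]
Since $\theta'/\theta\to0$, \eqref{eq:outer} and Lemma \ref{lem:basic} give $\delta q'\log q'=o_P(1)$, and (i) follows. So $\nu$ is off-diagonal. Lemma \ref{lem:escape} and Proposition \ref{prop:ryz} complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We use the standard special flow representation, see \cite{Rav,KKU}. In a minimal component choose a cross-section with endpoints on outgoing separatrices, so that every interior point of $\Xi$ lies on an incoming separatrix. For a typical flow, the return map belongs to the full measure set of Theorem \ref{thm:iet}.

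The time of passage near a non-degenerate saddle has the form $-b_1(x)\log|x|+b_2(x)$, where $b_1,b_2$ are smooth on each side and $b_1(0)>0$. So the roof satisfies Definition \ref{def:roof}, and both ends at each interior point of $\Xi$ are singular. By irreducibility, the two remaining ends are images of such ends. Hence the roof is asymmetric or symmetric of saddle type, and Theorem \ref{thm:iet} applies.

Graphs of elements of the centralizer are ergodic self-joinings, so the centralizer is $\{T_t\}$. For a weakly mixing flow with minimal self-joinings, each non-trivial factor is the algebra fixed by a compact subgroup of the centralizer \cite{JR}. As $\mathbb R$ has no non-trivial compact subgroup, the flow is prime. The escape property, applied to a compact subset of the diagonal, excludes rigidity. So the flow has no non-trivial rigid factor, that is, it is mildly mixing.
\end{proof}

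\end{document}
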